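\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[OT2,T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{notate}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\FF}{{\mathbf F}}
\newcommand{\mmu}{\boldsymbol{\mu}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
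\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Supp}{Supp}
\setlist[enumerate]{leftmargin=*}

\title{A short proof of Massey vanishing for global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harpaz and Wittenberg proved that over a number field~$k$, for any
prime~$p$, every defined Massey product of $n\geq 3$ classes in
$H^1(k,\ZZ/p\ZZ)$ contains~$0$. We give a short proof, valid over all global
fields, whose only arithmetic ingredients are Chebotarev's theorem and local
and global duality for finite Galois modules.
\end{abstract}

\maketitle

\section{Introduction}

The cohomology of a differential graded ring carries more structure than its
multiplication. When products of cohomology classes vanish, the cochains that
witness their vanishing can be assembled into new classes, the \emph{Massey
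products}~\cite{Mas58}. In topology, these detect phenomena that cup products
miss, such as the linking of the Borromean rings. In Galois theory, it is
their tendency to vanish that is of interest, since it sets absolute Galois
groups apart from other profinite groups.

Let $k$ be a field with absolute Galois group~$\Gamma_k$, let $p$ be a prime
and let $\alpha_0,\dots,\alpha_{n-1}\in H^1(k,\FF_p)$. We adopt the indexing
and the signs of~\cite{HW23}. Thus, a \emph{defining system} for these classes
consists of continuous maps $a_{i,j}\colon\Gamma_k\to\FF_p$, indexed by the
pairs $0\leq i<j\leq n$ other than $(0,n)$, such that $a_{i,i+1}=\alpha_i$ and
\begin{equation}\label{e:system}
\partial a_{i,j}=-\sum_{i<m<j}a_{i,m}\cup a_{m,j}.
\end{equation}
Its \emph{value} is the class in $H^2(k,\FF_p)$ of the cocycle
$-\sum_{0<m<n}a_{0,m}\cup a_{m,n}$. The Massey product
$\langle\alpha_0,\dots,\alpha_{n-1}\rangle$ is the set of all such values. It
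is \emph{defined} if it is non-empty and it \emph{vanishes} if it
contains~$0$. Following the work of Hopkins and Wickelgren~\cite{HoW15} on
triple products, Mináč and Tân \cite{MT17,MT16} proposed the \emph{Massey
vanishing conjecture}:

\begin{conj}[Mináč, Tân]\label{c:massey}
If $n\geq 3$, a Massey product of $n$ classes in $H^1(k,\FF_p)$ vanishes
whenever it is defined.
\end{conj}

Some hypothesis on~$k$ is needed: in a recent preprint, Mináč, Tân and
Tho~\cite{MTT26} construct counterexamples with $n=4$ for every odd~$p$. On
the positive side, the cases in which the conjecture has been established
include:
\begin{enumerate}
\item $n=3$, over any field \cite{Mat14,EM17,MT16};
\item $n=4$ and $p=2$, first over number fields~\cite{GMT18} and then over any
field~\cite{MS25};
\item all $n$ and $p$, over local fields~\cite{MT17} and over fields of
virtual cohomological dimension at most~$1$ \cite{PSz18};
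\item all $n$ and $p$, over number fields, by Harpaz and
Wittenberg~\cite{HW23}.
\end{enumerate}
For number fields without a primitive $p$-th root of unity, Maire, Mináč,
Ramakrishna and Tân~\cite{MMRT24} have since obtained a stronger vanishing
property by other means. For general number fields, and in particular for
$p=2$, the only proof of~(4) that we know of is the original one. It looks for
a rational point on a splitting variety, a homogeneous space constructed by
Pál and Schlank~\cite{PS22}. A theorem proved by the fibration method
\cite[Théorème~B]{HW20} shows that the Brauer--Manin obstruction is the only
obstruction to the existence of such a point. One must then control the
unramified Brauer group. This requires the vanishing of a Bogomolov multiplier
and, for $n\leq 6$, a study of conjugacy classes of unitriangular matrices.

The purpose of this paper is to give a direct proof of~(4) within Galois
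cohomology. The argument is the same for all~$n$. It also covers global
function fields, and it shows that only the first row and the last column of a
defining system need to be changed.

\begin{thm}\label{t:main}
Let $k$ be a global field, $p$ a prime and $n\geq 3$. If
$\alpha_0,\dots,\alpha_{n-1}\in H^1(k,\FF_p)$ admit a defining system
$\{a_{i,j}\}$, then they admit a defining system $\{a'_{i,j}\}$ of value~$0$
such that $a'_{i,j}=a_{i,j}$ for $1\leq i<j\leq n-1$. In particular,
Conjecture~\ref{c:massey} holds for~$k$.
\end{thm}

The proof has three steps. In \S\ref{s:cup} we recall that the value of a
defining system is, up to sign, the cup product of its first row with its last
column. In \S\ref{s:support} we ask when a class $c\in H^2(k,\FF_p)$ can be
written as $x\cup\gamma$, for a given class~$\gamma$ of degree~$1$ in a finite
Galois module. Clearly $c$ must vanish at every place where $\gamma$ does.
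This does not suffice, and Poitou--Tate duality locates the obstruction among
the classes that are everywhere locally multiples of~$\gamma$. The main idea
is that there is no need to compute it: \emph{a class which obstructs can be
used to modify~$\gamma$ so that it vanishes at more places}. The obstruction
therefore disappears once $\gamma$ has minimal support
(Proposition~\ref{p:key}). In \S\ref{s:main} we apply this to a class~$\gamma$
built from~$\alpha_0$ and the last column, and deduce Theorem~\ref{t:main}.
A final section, \S\ref{s:limits}, which the proof does not use, discusses the
limits of the method.

The closest earlier argument is that of Mináč and Tân~\cite{MT15}, who treated
$n=3$ over global fields containing~$\mmu_p$ by Poitou--Tate duality. In that
case the obstruction group is always zero. Two ideas come from~\cite{HW23}.
The entries that we adjust in the last step are those of the subgroup
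$\mathrm P^{1,n-2}$ with which the local problem is solved in
\cite[\S5]{HW23}, and our use of homotheties when $\mmu_p\not\subset k$
parallels \cite[\S4]{HW23}. Choosing a vector of minimal support is a
classical device, familiar from the proof of the linear independence of
characters; its use to remove the Poitou--Tate obstruction appears to be new.
No result of \cite{MT15}, \cite{HW20} or \cite{HW23} is used in the proof.

\section{Higher Massey products as cup products}\label{s:cup}

This section translates defining systems into the cohomology of Galois
modules. The translation is a well-known form of Dwyer's description of Massey
products by unitriangular matrices~\cite{Dwy75}, and it is valid over any
field~$k$.

\begin{notate}
A \emph{module} is a finite-dimensional $\FF_p$-vector space with a continuous
linear action of~$\Gamma_k$. It is \emph{unipotent} if $\Gamma_k$ acts through
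a $p$-group. Quotients, duals and extensions of unipotent modules are
unipotent. We write $M^*=\Hom(M,\FF_p)$, and the cup product
$H^1(k,M^*)\times H^1(k,M)\to H^2(k,\FF_p)$ is taken with respect to
evaluation. A morphism $f\colon M\to N$ induces maps
$f_*\colon H^1(k,M)\to H^1(k,N)$ and $f^*\colon H^1(k,N^*)\to H^1(k,M^*)$,
which satisfy $f^*x\cup y=x\cup f_*y$.
\end{notate}

Let $n\geq 3$ and let $\{a_{i,j}\}$ be a defining system for
$\alpha_0,\dots,\alpha_{n-1}$. Written out, \eqref{e:system} reads
\begin{equation}\label{e:explicit}
a_{i,j}(\sigma\tau)=a_{i,j}(\sigma)+a_{i,j}(\tau)
+\sum_{i<m<j}a_{i,m}(\sigma)a_{m,j}(\tau).
\end{equation}
We call $\{a_{i,j}\}_{1\leq i<j\leq n-1}$ the \emph{middle block} of the
system. Let $\rho(\sigma)$ be the upper unitriangular matrix, with rows and
columns indexed by $1,\dots,n-1$, whose entries above the diagonal are the
$a_{i,j}(\sigma)$. By~\eqref{e:explicit}, the map $\rho$ is a homomorphism,
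and it makes the space $M=\FF_p^{n-1}$ of column vectors into a unipotent
module. The inclusion $\iota\colon\FF_p\to M$ of the first coordinate and the
projection $\eps\colon M\to\FF_p$ onto the last one are morphisms of modules.
Since $n\geq 3$, we have $\eps\circ\iota=0$.

\begin{prop}\label{p:cup}
The values of the defining systems for $\alpha_0,\dots,\alpha_{n-1}$ with this
middle block are exactly the classes $-a\cup b$, where $a\in H^1(k,M^*)$ and
$b\in H^1(k,M)$ satisfy $\iota^*a=\alpha_0$ and $\eps_*b=\alpha_{n-1}$.
\end{prop}

\begin{proof}
The remaining cochains form a row $u=(a_{0,j})_{0<j<n}$ and a column
$w=(a_{i,n})_{0<i<n}$. For these, the equations~\eqref{e:explicit} amount to
\[
u(\sigma\tau)=u(\sigma)\rho(\tau)+u(\tau),\qquad
w(\sigma\tau)=w(\sigma)+\rho(\sigma)w(\tau).
\]
View $M^*$ as the space of row vectors, on which $\sigma$ acts by right
multiplication by $\rho(\sigma)^{-1}$, and set
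$\tilde u(\sigma)=u(\sigma)\rho(\sigma)^{-1}$. The two equations say precisely
that $\tilde u$ and~$w$ are cocycles with values in $M^*$ and in~$M$. The
first coordinate of~$\tilde u$ is~$a_{0,1}$ and the last coordinate of~$w$
is~$a_{n-1,n}$. As $H^1(k,\FF_p)=\Hom(\Gamma_k,\FF_p)$, the conditions
$a_{0,1}=\alpha_0$ and $a_{n-1,n}=\alpha_{n-1}$ are therefore equivalent to
$\iota^*[\tilde u]=\alpha_0$ and $\eps_*[w]=\alpha_{n-1}$. Finally,
\[
(\tilde u\cup w)(\sigma,\tau)=\tilde u(\sigma)\rho(\sigma)w(\tau)
=u(\sigma)w(\tau)=\sum_{0<m<n}(a_{0,m}\cup a_{m,n})(\sigma,\tau).\qedhere
\]
\end{proof}

\section{Classes of minimal support and arithmetic duality}\label{s:support}

In this section, $k$ is a global field of characteristic different from~$p$.
Places of~$k$ include the archimedean ones, and $z_v$ denotes the restriction
of a cohomology class~$z$ to the completion~$k_v$.

\begin{define}
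Let $N$ be a module. The \emph{support} $\Supp(z)$ of $z\in H^i(k,N)$ is the
set, possibly infinite, of places~$v$ such that $z_v\neq 0$. The classes of
empty support form the subgroup $\Sha^i(k,N)$. For $\gamma\in H^1(k,N)$, the
space of \emph{local multiples} of~$\gamma$ is
\[
D(\gamma)=\{z\in H^1(k,N)\mid z_v\in\FF_p\gamma_v\text{ for every place }v\}.
\]
\end{define}

The scalar is allowed to depend on~$v$. If $z\in D(\gamma)$, then
$\Supp(z)\subseteq\Supp(\gamma)$ and $D(z)\subseteq D(\gamma)$. Our aim is the
following statement.

\begin{prop}\label{p:key}
Let $\pi\colon N\to T$ be a morphism from a unipotent module to a module with
trivial action, and let $\gamma\in H^1(k,N)$. There exists
$\gamma'\in D(\gamma)$ such that $\pi_*\gamma'=\pi_*\gamma$ and such that
every $c\in H^2(k,\FF_p)$ with $\Supp(c)\subseteq\Supp(\gamma')$ is of the
form $x\cup\gamma'$ for some $x\in H^1(k,N^*)$.
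\end{prop}

We shall use three classical theorems. In their statements, $N$ is any module
and $N(1)=N\otimes\mmu_p=\Hom(N^*,\mmu_p)$.
\begin{enumerate}[label=(\Alph*)]
\item\label{i:cheb}
\emph{Chebotarev's theorem.} If $L/k$ is a finite Galois extension, every
cyclic subgroup of $\Gal(L/k)$ is the decomposition group of a finite place
of~$L$.
\item\label{i:local}
\emph{Local duality} \cite[I, Corollary~2.3 and Theorem~2.13]{Mil06}. If
$\mmu_p\not\subset k_v$, then $H^2(k_v,\FF_p)=0$. If $\mmu_p\subset k_v$, then
$H^2(k_v,\FF_p)$ has dimension at most~$1$ and the cup product
$H^1(k_v,N^*)\times H^1(k_v,N)\to H^2(k_v,\FF_p)$ is non-degenerate.
\item\label{i:global}
\emph{Poitou--Tate duality} \cite[I, Theorem~4.10(a)]{Mil06},
\cite[Theorem~8.6.7]{NSW08}. The groups $\Sha^2(k,N^*)$ and $\Sha^1(k,N(1))$
are finite and dual to each other, functorially in~$N$.
\end{enumerate}
The proof of Proposition~\ref{p:key} rests on two lemmas. The first collects
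standard facts.

\begin{lem}\label{l:standard}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $T$ is a module with trivial action, then $D(f)=\FF_p f$ for all
$f\in H^1(k,T)$. In particular, $\Sha^1(k,T)=D(0)=0$.
\item If $\mmu_p\not\subset k$ and $E$ is a unipotent module, then
$\Sha^1(k,E(1))=0$.
\item One has $\Sha^2(k,\FF_p)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $g\in D(f)$ and view $f$ and $g$ as homomorphisms $\Gamma_k\to T$.
By~\ref{i:cheb}, we have $g(\sigma)\in\FF_p f(\sigma)$ for every
$\sigma\in\Gamma_k$. Hence $\Ker(f)\subseteq\Ker(g)$, and $g=h\circ f$ for an
endomorphism~$h$ of the vector space $f(\Gamma_k)$ that maps every line into
itself. Such an endomorphism is scalar.

(ii) Let $G=\Gal(L/k)$ be the image of $\Gamma_k$ in $\GL(E(1))$. By~(i)
applied over~$L$, the elements of $\Sha^1(k,E(1))$ vanish over~$L$, so they
are inflated from $H^1(G,E(1))$. Choose $\sigma\in\Gamma_k$ acting on~$\mmu_p$
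by a scalar $\omega\in\FF_p^*$ with $\omega\neq 1$. For large~$m$, the element
$\sigma^{p^m}$ acts trivially on~$E$ and still acts by~$\omega$ on~$\mmu_p$.
Thus $G$ contains the homothety~$\omega$. For any cocycle $f\colon G\to E(1)$
and any $g\in G$, the equality $f(\omega g)=f(g\omega)$ gives
$(\omega-1)f(g)=(g-1)f(\omega)$, so that $f$ is a coboundary.

(iii) We have $\Sha^1(k,\mmu_p)=0$ by~(i) if $\mmu_p\subset k$ and by~(ii)
otherwise. Apply~\ref{i:global}.
\end{proof}

A class $\gamma\in H^1(k,N)$, represented by a cocycle~$g$, determines an
extension
\begin{equation}\label{e:extension}
0\to N\to E_\gamma\to\FF_p\to 0,
\end{equation}
where $E_\gamma$ is the vector space $N\oplus\FF_p$ with the action
$\sigma(m,t)=(\sigma m+tg(\sigma),t)$. Let $K$ be $k$ or one of its
completions. The boundary map of~\eqref{e:extension} sends
$1\in H^0(K,\FF_p)$ to the restriction~$\gamma_K$ of~$\gamma$, so we have an
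exact sequence
\begin{equation}\label{e:h1}
0\to\FF_p\gamma_K\to H^1(K,N)\to H^1(K,E_\gamma)\to H^1(K,\FF_p).
\end{equation}
The dual of~\eqref{e:extension} gives an exact sequence
\begin{equation}\label{e:h2}
H^1(K,N^*)\xrightarrow{\ x\,\mapsto\,x\cup\gamma_K\ }H^2(K,\FF_p)
\to H^2(K,E_\gamma^*)\to H^2(K,N^*).
\end{equation}
To identify the first map, lift a cocycle~$x$ to the cochain~$\tilde x$ given
by $\tilde x(\sigma)(m,t)=x(\sigma)(m)$. The value of
$\partial\tilde x(\sigma,\tau)$ at $(0,1)$ is
$x(\tau)(g(\sigma^{-1}))=-(\sigma x(\tau))(g(\sigma))$, so the boundary of~$x$
is $-\gamma_K\cup x=x\cup\gamma_K$.

\begin{lem}\label{l:criterion}
Let $N$ be a module and $\gamma\in H^1(k,N)$. Suppose that the map
$\Sha^1(k,N(1))\to\Sha^1(k,E_\gamma(1))$ is surjective. Then every
$c\in H^2(k,\FF_p)$ with $\Supp(c)\subseteq\Supp(\gamma)$ is of the form
$x\cup\gamma$ for some $x\in H^1(k,N^*)$.
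\end{lem}

\begin{proof}
For every place~$v$, the class $c_v$ lies in $H^1(k_v,N^*)\cup\gamma_v$. This
is clear if $c_v=0$; otherwise $\gamma_v\neq 0$ and it follows
from~\ref{i:local}. By~\eqref{e:h2}, the image of~$c$ in $H^2(k,E_\gamma^*)$
therefore belongs to the kernel of $\Sha^2(k,E_\gamma^*)\to\Sha^2(k,N^*)$.
This kernel is zero by~\ref{i:global} and the hypothesis. We conclude
by~\eqref{e:h2} with $K=k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
If $\mmu_p\not\subset k$, then $\Sha^1(k,E_\gamma(1))=0$ by
Lemma~\ref{l:standard}(ii), and Lemma~\ref{l:criterion} shows that we may take
$\gamma'=\gamma$. From now on, we assume that $\mmu_p\subset k$ and fix an
isomorphism $\mmu_p\simeq\FF_p$.

By~\eqref{e:h1} over the completions of~$k$, the space $D(\gamma)$ is the
inverse image of $\Sha^1(k,E_\gamma)$ in $H^1(k,N)$. Since
$\Sha^1(k,\FF_p)=0$, the sequence~\eqref{e:h1} over~$k$ then yields an exact
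sequence
\begin{equation}\label{e:D}
0\to\FF_p\gamma\to D(\gamma)\to\Sha^1(k,E_\gamma)\to 0.
\end{equation}
In particular $D(\gamma)$ is finite, by~\ref{i:global}. Among the elements of
the finite non-empty set
\[
X=\{\delta\in D(\gamma)\mid\pi_*\delta=\pi_*\gamma\},
\]
choose one, $\gamma'$, whose support is minimal for inclusion. We claim that
\begin{equation}\label{e:claim}
D(\gamma')=\FF_p\gamma'+\Sha^1(k,N).
\end{equation}

The right-hand side is contained in the left-hand side. Conversely, let
$z\in D(\gamma')$. Then $\pi_*z\in D(\pi_*\gamma')$, so that
$\pi_*z=\lambda\pi_*\gamma'$ for some $\lambda\in\FF_p$, by
Lemma~\ref{l:standard}(i). After replacing $z$ with $z-\lambda\gamma'$, we may
assume that $\pi_*z=0$. Suppose that $z_v\neq 0$ for some place~$v$. Then
$\gamma'_v\neq 0$ and $z_v=t\gamma'_v$ with $t\in\FF_p^*$. The class
\[
\gamma''=\gamma'-t^{-1}z
\]
lies in $D(\gamma')\subseteq D(\gamma)$ and satisfies
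$\pi_*\gamma''=\pi_*\gamma$, so it belongs to~$X$. Its support is contained in
$\Supp(\gamma')\setminus\{v\}$, which contradicts the choice of~$\gamma'$.
Hence $z\in\Sha^1(k,N)$, and \eqref{e:claim} is proved.

By~\eqref{e:claim} and the sequence~\eqref{e:D} for~$\gamma'$, the map
$\Sha^1(k,N)\to\Sha^1(k,E_{\gamma'})$ is surjective. Thus
Lemma~\ref{l:criterion} applies to~$\gamma'$.
\end{proof}

\section{Proof of the main theorem}\label{s:main}

We can now prove Theorem~\ref{t:main}. In view of Proposition~\ref{p:cup}, it
suffices to establish the following statement about cup products.

\begin{thm}\label{t:cup}
Let $k$ be a global field and $M$ a unipotent module. Let
$\iota\colon\FF_p\to M$ and $\eps\colon M\to\FF_p$ be morphisms such that
$\iota$ is injective and $\eps\circ\iota=0$. For any $a\in H^1(k,M^*)$ and
$b\in H^1(k,M)$, there exist $a'\in H^1(k,M^*)$ and $b'\in H^1(k,M)$ such that
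\[
\iota^*a'=\iota^*a,\qquad \eps_*b'=\eps_*b,\qquad a'\cup b'=0.
\]
\end{thm}

\begin{proof}
If $k$ has characteristic~$p$, then $H^2(k,\FF_p)=0$ by Artin--Schreier theory
and there is nothing to prove. Assume that it does not. Set $\alpha=\iota^*a$,
and define $Q$ by the exact sequence
\begin{equation}\label{e:Q}
0\to\FF_p\xrightarrow{\ \iota\ }M\xrightarrow{\ q\ }Q\to 0.
\end{equation}
As $\eps\circ\iota=0$, we can write $\eps=\bar\eps\circ q$ with
$\bar\eps\colon Q\to\FF_p$. Apply Proposition~\ref{p:key} to
\[
N=\FF_p\oplus Q,\qquad
\pi=\mathrm{id}\oplus\bar\eps\colon N\to\FF_p\oplus\FF_p,\qquad
\gamma=(\alpha,q_*b).
\]
The resulting class has the form $\gamma'=(\alpha,\beta)$, where
$\beta\in D(q_*b)$ and $\bar\eps_*\beta=\eps_*b$.

Let us first lift $\beta$ to~$M$. For each place~$v$, the class $\beta_v$ is a
multiple of~$q_*b_v$, so it comes from $H^1(k_v,M)$. The image of~$\beta$ by
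the boundary map of~\eqref{e:Q} therefore lies in $\Sha^2(k,\FF_p)$, which is
zero by Lemma~\ref{l:standard}(iii). Hence $\beta=q_*b_1$ for some
$b_1\in H^1(k,M)$, and $\eps_*b_1=\eps_*b$.

Next, we check that $c=a\cup b_1$ satisfies
$\Supp(c)\subseteq\Supp(\gamma')$. Let $v$ be a place at which $\alpha_v=0$
and $\beta_v=0$. Since $\iota^*a_v=0$, the dual of~\eqref{e:Q} shows that
$a_v=q^*\xi$ for some $\xi\in H^1(k_v,Q^*)$. It follows that
$c_v=\xi\cup\beta_v=0$.

By the defining property of~$\gamma'$, there are thus $y\in H^1(k,\FF_p)$ and
$x\in H^1(k,Q^*)$ such that
\[
c=y\cup\alpha+x\cup\beta.
\]
Set $a'=a-q^*x$ and $b'=b_1+\iota_*y$. As $q\circ\iota=0$ and
$\eps\circ\iota=0$, we have $\iota^*a'=\iota^*a$, $\eps_*b'=\eps_*b$ and
$q^*x\cup\iota_*y=0$. Consequently
\[
a'\cup b'=a\cup b_1+a\cup\iota_*y-q^*x\cup b_1
=c+\alpha\cup y-x\cup\beta=0,
\]
because $\alpha\cup y=-y\cup\alpha$.
\end{proof}

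\section{Limits of the method}\label{s:limits}

We close with two comments on what cannot be dispensed with. The first is that
in Proposition~\ref{p:key}, one cannot always take $\gamma'=\gamma$.

\begin{example}
Let $p=2$, $k=\QQ$ and $G=\Gal(\QQ(\sqrt{13},\sqrt{17})/\QQ)$. All
decomposition groups in~$G$ are cyclic. Let $s_1,s_2$ be a basis of~$G$, with
dual basis $\chi_1,\chi_2$, and let $J$ be the quotient of $\FF_2[G]$ by its
invariant line. The boundary map $H^1(H,J)\to H^2(H,\FF_2)$ is an isomorphism
for every subgroup $H\subseteq G$. Let $z_i\in H^1(\QQ,J)$ be the inflation of
the class corresponding to $\chi_i\cup(\chi_1+\chi_2)$. Since inflation is
injective in degree~$1$, the support of~$z_i$ is the set of places with
decomposition group~$\langle s_i\rangle$. These two supports are disjoint, and
we can pick a prime~$v_i$ in each. Let
$\gamma=(z_1,z_2)\in H^1(\QQ,J\oplus J)$ and let $c$ be the class of the
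quaternion algebra ramified exactly at $v_1$ and~$v_2$. Then
$\Supp(c)\subseteq\Supp(\gamma)$. However, an equality
$c=x_1\cup z_1+x_2\cup z_2$ would force $x_1\cup z_1$ to have
support~$\{v_1\}$, contrary to the global reciprocity law.
\end{example}

The second concerns the coefficients.

\begin{rem}
We have used repeatedly that $\FF_p$ is a field, notably when dividing by~$t$
in the proof of Proposition~\ref{p:key}. This is consistent with
\cite[\S7]{HW23}, where Massey vanishing is shown to fail over~$\QQ$ with
coefficients in~$\ZZ/8\ZZ$. That section also proves a variant of Massey
vanishing with coefficients in one-dimensional modules with non-trivial Galois
action. The module~$M$ need not be unipotent in that setting, and we do not
treat it here.
\end{rem}

\begin{thebibliography}{MMRT24}

\bibitem[Dwy75]{Dwy75}
W.~G. Dwyer, \emph{Homology, Massey products and maps between groups},
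J. Pure Appl. Algebra \textbf{6} (1975), 177--190.

\bibitem[EM17]{EM17}
I.~Efrat and E.~Matzri, \emph{Triple Massey products and absolute Galois
groups}, J. Eur. Math. Soc. \textbf{19} (2017), 3629--3640.

\bibitem[GMT18]{GMT18}
P.~Guillot, J.~Mináč and A.~Topaz, \emph{Four-fold Massey products in Galois
cohomology}, with an appendix by O.~Wittenberg, Compos. Math. \textbf{154}
(2018), 1921--1959.

\bibitem[HW20]{HW20}
Y.~Harpaz and O.~Wittenberg, \emph{Zéro-cycles sur les espaces homogènes et
problème de Galois inverse}, J. Amer. Math. Soc. \textbf{33} (2020), 775--805.

\bibitem[HW23]{HW23}
Y.~Harpaz and O.~Wittenberg, \emph{The Massey vanishing conjecture for number
fields}, Duke Math. J. \textbf{172} (2023), 1--41; arXiv:1904.06512.

\bibitem[HoW15]{HoW15}
M.~J. Hopkins and K.~G. Wickelgren, \emph{Splitting varieties for triple
Massey products}, J. Pure Appl. Algebra \textbf{219} (2015), 1304--1319.

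\bibitem[MMRT24]{MMRT24}
C.~Maire, J.~Mináč, R.~Ramakrishna and N.~D. Tân, \emph{On the strong Massey
property for number fields}, arXiv:2409.01028.

\bibitem[Mas58]{Mas58}
W.~S. Massey, \emph{Some higher order cohomology operations}, Symposium
internacional de topología algebraica, UNAM and UNESCO, Mexico City, 1958,
145--154.

\bibitem[Mat14]{Mat14}
E.~Matzri, \emph{Triple Massey products in Galois cohomology},
arXiv:1411.4146.

\bibitem[MS25]{MS25}
A.~Merkurjev and F.~Scavia, \emph{The Massey vanishing conjecture for fourfold
Massey products modulo~$2$}, Ann. Sci. Éc. Norm. Supér. (2025).

\bibitem[Mil06]{Mil06}
J.~S. Milne, \emph{Arithmetic duality theorems}, second ed., BookSurge, 2006.

\bibitem[MT15]{MT15}
J.~Mináč and N.~D. Tân, \emph{Triple Massey products over global fields},
Doc. Math. \textbf{20} (2015), 1467--1480; arXiv:1403.4586.

\bibitem[MT16]{MT16}
J.~Mináč and N.~D. Tân, \emph{Triple Massey products vanish over all fields},
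J. Lond. Math. Soc. (2) \textbf{94} (2016), 909--932.

\bibitem[MT17]{MT17}
J.~Mináč and N.~D. Tân, \emph{Triple Massey products and Galois theory},
J. Eur. Math. Soc. \textbf{19} (2017), 255--284.

\bibitem[MTT26]{MTT26}
J.~Mináč, N.~D. Tân and N.~X. Tho, \emph{Counterexamples to the Massey
Vanishing Conjecture for odd primes}, arXiv:2612.45703.

\bibitem[NSW08]{NSW08}
J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields},
second ed., Grundlehren Math. Wiss., vol.~323, Springer, 2008.

\bibitem[PS22]{PS22}
A.~Pál and T.~M. Schlank, \emph{Brauer--Manin obstruction to the local-global
principle for the embedding problem}, Int. J. Number Theory \textbf{18}
(2022), 1535--1565.

\bibitem[PSz18]{PSz18}
A.~Pál and E.~Szabó, \emph{The strong Massey vanishing conjecture for fields
with virtual cohomological dimension at most~$1$}, arXiv:1811.06192.

\end{thebibliography}

\end{document}
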